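\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbC}{\mathbb C}\newcommand{\bbE}{\mathbb E}
\newcommand{\bbG}{\mathbb G}\newcommand{\bbP}{\mathbb P}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbV}{\mathbb V}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}\newcommand{\ux}{\underline x}\newcommand{\fS}{\mathfrak S}
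\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Chow}{Chow}\DeclareMathOperator{\DM}{DM}\DeclareMathOperator{\KMM}{KMM}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Alt}{Alt}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The standard conjectures versus Kimura finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Grothendieck's standard conjectures, taken for all Weil cohomologies, imply the Kimura--O'Sullivan conjecture: the Chow motive and the non-commutative motive of every smooth projective complex variety are then finite dimensional. The main step assumes only the Lefschetz conjecture for Betti cohomology. It shows that every tensor functor from Chow motives to super vector spaces degenerates to a Weil cohomology satisfying both Lefschetz theorems. We give three applications: (1) the Hodge conjecture implies that all K3 surfaces have finite dimensional motives; (2) the standard conjectures imply that the Betti realization of geometric motives is conservative; (3) they imply the rationality of motivic zeta functions with values in Chow motives or in non-commutative motives.
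\end{abstract}

\maketitle

\section{Introduction}
Grothendieck's theory of pure motives rests on the \emph{standard conjectures}; see \cite{Kl2}. In characteristic zero their main content is an existence statement: the inverse of the hard Lefschetz isomorphism should be induced by an algebraic cycle. They concern cycles modulo homological equivalence only.

Some decades later Kimura \cite{Ki} and O'Sullivan proposed a conjecture about rational equivalence. It predicts that the Chow motive $M(X)$ of every smooth projective variety is \emph{Kimura-finite}, that is, $M(X)=M_+\oplus M_-$ with $\Alt^N M_+=\Sym^N M_-=0$ for some $N$. This holds for motives built from curves and is open already for K3 surfaces; see \cite{FF} for recent progress. Tabuada \cite{Ta} carried the notion over to Kontsevich's category $\KMM_\bbQ^\natural$ of non-commutative motives, and showed that the non-commutative motive $NC(X)$ inherits it from $M(X)$.

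The known derivations of Kimura finiteness start from another conjecture about rational equivalence: Voevodsky's nilpotence conjecture or the Bloch--Beilinson--Murre conjectures \cite[Ch.~11--12]{An}, or the conservativity conjecture \cite{Ay4,Bo2}. This raises a basic question.

\medbreak
\noindent\textbf{Question:} \textit{Is the finiteness of motives a further hypothesis, or is it already forced by the standard conjectures?}
\medbreak

We show that it is forced. We work over $\bbC$. A \emph{Weil cohomology} is one in the sense of Kleiman \cite[\S3]{Kl2}, so the weak and hard Lefschetz theorems are among its axioms.

\begin{theorem}\label{thm:main}
Assume that the standard conjecture of Lefschetz type holds for every Weil cohomology. Then $M(X)$ and $NC(X)$ are Kimura-finite for every smooth projective variety $X$.
\end{theorem}

Most of the proof uses a weaker assumption, which follows from the Hodge conjecture:
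\begin{itemize}
\item[(B)] \emph{The standard conjecture of Lefschetz type holds for the Betti cohomology of all smooth projective complex varieties.}
\end{itemize}
Under (B), the Betti K\"unneth projectors are algebraic, and Betti homological equivalence agrees with numerical equivalence \cite{Kl2}.

Let $\Chow$ be the category of Chow motives with coefficients in $\Lambda=\overline\bbQ$. A \emph{fiber functor} is a $\Lambda$-linear symmetric monoidal functor $V$ from $\Chow$ to finite dimensional super vector spaces over a field containing $\Lambda$. We write $V(X)$ for $V(M(X))$.

\begin{theorem}\label{thm:fiber}
Assume \emph{(B)}.
\begin{itemize}
\item[(i)] A morphism of Chow motives which is killed by all fiber functors is $\otimes$-nilpotent.
\item[(ii)] Every fiber functor $V$ has a canonical finite filtration $F$ such that $X\mapsto\mathrm{gr}_FV(X)$ is a Weil cohomology.
\end{itemize}
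\end{theorem}

Thus any failure of finiteness is detected by some Weil cohomology.

The proof has three stages. Hecke modifications of rank $r$ bundles on a curve satisfy an antisymmetry relation of degree $r+1$ modulo rational equivalence, and the geometric Langlands theorem \cite{FGV,Ga} links them to any local system of geometric origin (\S\ref{sec:hecke}). Under (B) the link is algebraic, and the relation passes to smooth affine varieties (\S\ref{sec:affine}). Two tensor power arguments then give the Lefschetz theorems for an arbitrary fiber functor (\S\S\ref{sec:fiber}--\ref{sec:proof}).

Several ideas are borrowed. Computing correspondences on a universal family, to pass from homological to rational equivalence, is Voisin's method \cite{Vo}. Ayoub \cite{Ay2} used nearby cycles to reduce Schur finiteness to the case of hypersurfaces. The construction of fiber functors is Deligne's \cite{De3}; see also O'Sullivan \cite{OS}. Squaring a local invariant class to bound its weight comes from \cite[\S1.8]{De2}, and generic Kummer twists come from Gabber--Loeser \cite{GL}.

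The next two sections describe applications. Their proofs are in \S\ref{sec:rest}.

\section{Kimura finiteness and Betti numbers}
The \emph{sign conjecture} for $X$ and a Weil cohomology $H$ asserts that the projector onto $H^{\mathrm{even}}(X)$ is a linear combination of algebraic correspondences. It is a weak form of the K\"unneth conjecture. Theorem~\ref{thm:main} can be refined to a statement about one variety at a time.

\begin{theorem}\label{thm:crit}
Assume \emph{(B)}. For a smooth projective variety $X$ the following are equivalent:
\begin{itemize}
\item[(i)] $M(X)$ is Kimura-finite;
\item[(ii)] $NC(X)$ is Kimura-finite;
\item[(iii)] the sign conjecture holds for $X$ and every Weil cohomology;
\item[(iv)] $\dim H^*(X)$ is the same for all Weil cohomologies $H$.
\end{itemize}
\end{theorem}

Condition (iv) can often be checked from the Lefschetz theorems.

\begin{theorem}\label{thm:K3}
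Assume \emph{(B)}. Then $M(X)$ is Kimura-finite when $X$ is a projective K3 surface, and when $X$ is obtained by taking successive smooth very ample divisors in an abelian variety or in a product of curves.
\end{theorem}

\begin{remark}
All these results are implications; we do not prove the standard conjectures. We also do not know whether (B) implies condition (iv) for every $X$. This is the only reason why Theorem~\ref{thm:main} refers to Weil cohomologies other than the classical ones. All that is used about them is the sign conjecture, which is necessary for the conclusion.
\end{remark}

\section{Conservativity and motivic zeta functions}
The conservativity conjecture \cite[\S2]{Ay4} predicts that a geometric motive with zero Betti realization is zero. Its analogue for admissible subcategories concerns Hochschild homology. Recall also from \cite{Ta} the motivic measures $\mu_{GS}$ and $\mu_{NC}$, with values in the Grothendieck rings of rational Chow motives and of non-commutative motives, and the associated Kapranov zeta functions.

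\begin{theorem}\label{thm:cons}
Assume the hypothesis of Theorem~\ref{thm:main}, and let $X$ be smooth and projective.
\begin{itemize}
\item[(i)] The Betti realization is conservative on Voevodsky's category $\DM_{\mathrm{gm}}(\bbC,\bbQ)$.
\item[(ii)] If $\cA\subset D^b(X)$ is admissible and $HH_*(\cA)=0$, then the motive of $\cA$ vanishes in $\KMM_\bbQ^\natural$.
\item[(iii)] The series $\zeta_{\mu_{GS}}(X;t)$ and $\zeta_{\mu_{NC}}(X;t)$ are rational.
\end{itemize}
\end{theorem}

\section{Some categories of motives}
Let $\DM(S)$ be the category of constructible motives over $S$ with coefficients in $\Lambda$. These categories have the six operations, which commute with the Betti realization. As a thick subcategory, $\DM(S)$ is generated by the Tate twists of the $\pi_*\one$, where $\pi$ is projective with smooth source; see \cite{Ay1,Ay3,CD}. We write $\Gamma$ and $\Gamma_c$ for the two direct images to the point, so that $M(X)=\Gamma(X,\one)$, and $\langle1\rangle$ for $(1)[2]$.

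A motive $M$ over a field \emph{has parity $n$} if $\Alt^N(M[n])=0$ for some $N$. This property passes to summands, is preserved by exact tensor functors, and can be checked after an algebraic extension of the field.

\subsection{Relative Chow motives}\label{sub:rel}
Let $S$ be smooth and connected. A \emph{relative Chow motive} is a summand, up to twist, of the motive of a smooth projective $S$-scheme. A morphism $u$ between the generic fibers of two such motives extends over $S$. The restriction $u_s$ to the fiber over a point $s$ is independent of the extension, as one sees by restricting first to a general smooth curve through $s$; see \cite[\S20.3]{Fu}. This \emph{specialization} respects compositions, tensor products and traces.

Suppose that a finite group acts on $S$ fixing $s$, and that the action lifts to the generic fibers. Then the action specializes to the fibers over $s$, and equivariant morphisms have equivariant specializations.

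\subsection{Kummer motives}
Given a unit $g$ and a character $\chi$ of $\mu_m$, let $\cL_\chi(g)$ be the $\chi$-part of the direct image of $\one$ along the covering $z^m=g$. A \emph{Kummer motive} is a tensor product of such objects.

\begin{lemma}\label{lem:clean}
\emph{(i)} Let $j$ be the inclusion of the complement of a normal crossing divisor in a smooth variety. If the Kummer motive $\cK$ is ramified along every component, then $j_!\cK\simeq j_*\cK$.

\emph{(ii)} Let $(g_1,\dots,g_l,\mu):Z\to\bbG_m^l\times S$ be proper and let $G\in\DM(Z)$. There is a finite set $\Xi\subset\bbZ^l\setminus\{0\}$ such that $\mu_!\to\mu_*$ is an isomorphism on $G\otimes\bigotimes_i\cL_{\chi_i}(g_i)$ whenever $\prod_i\chi_i^{v_i}\neq1$ for all $v\in\Xi$.
\end{lemma}
\begin{proof}
(i) \'Etale locally, $\cK$ is an isotypic part of the direct image along a covering $x_i\mapsto x_i^m$. On the covering, the cone of $j_!\one\to j_*\one$ is built from Tate twists of the constant motives on the boundary strata. The inertia group of a stratum acts trivially on these, so the isotypic part vanishes.

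(ii) By d\'evissage we may assume that $Z$ is smooth and $G=\one$. Choose a smooth compactification of $Z$ over $S$, with normal crossing boundary, on which the $g_i$ extend to maps to $\bbP^1$. By properness, the vector of orders of the $g_i$ along any boundary component is nonzero. Take for $\Xi$ the set of these vectors and apply (i).
\end{proof}

\subsection{Nearby cycles}
Let $i$ be the inclusion of the origin in $\bbA^1$, and let $y$ be the coordinate. For a motive $E$ on a punctured neighborhood $j$ of the origin, put $\partial E=i^*j_*E$. We use the following properties of Ayoub's nearby cycle functor $\Psi$ and of its unipotent part $\Upsilon$; see \cite[Ch.~3]{Ay1} and \cite{Ay2}.
\begin{itemize}
\item[(N1)] The functor $\Psi:\DM(\bbC(y))\to\DM(\bbC)$ is exact and symmetric monoidal.
\item[(N2)] The natural map $\partial E\to\Psi E$ is compatible with products. It factors through the direct summand $\Upsilon E$, and there is a triangle $\partial E\to\Upsilon E\to\Upsilon E(-1)$.
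\item[(N3)] If $q:\cU\to\bbA^1$ is smooth and $\cK$ is a Kummer motive on $\cU$, then the base change map $i^*q_*\cK\to\Gamma(\cU_0,\cK)$ factors through $\Psi(q_*\cK)$.
\end{itemize}

\subsection{Weights}\label{sub:weights}
Bondarko's weight complex functor $t:\DM(\bbC)\to K^b(\Chow)$ is exact, conservative and symmetric monoidal \cite{Bo1,Ao}. For a fiber functor $V$ put
$$\omega(M)=\bigoplus_wH^{-w}\bigl(V(tM)\bigr).$$
The summand of index $w$ is said to have \emph{weight} $w$, and its parity is the one given by $V$, shifted by $w$. The functor $\omega$ is homological and symmetric monoidal, and $[1]$ raises weights by one. The super dimension of $\omega(M)$ is the Euler characteristic $\chi(M)$ of the Betti realization. If $M$ has parity $n$, then $\omega(M)$ is purely of parity $n$, and so has dimension $|\chi(M)|$. For a Kummer motive $\cK$ on any variety $Z$, the weights of $\omega\Gamma_c(Z,\cK)$ are $\le0$.

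\section{Hecke modifications}\label{sec:hecke}
This section is unconditional. We say that a complex of sheaves is \emph{of geometric origin} if its perverse constituents are summands of shifts of complexes $R\pi_*\bbC$, where $\pi$ is projective with smooth source. By the decomposition theorem, realizations of constructible motives have this property. Hence it is stable under the six operations. It is also local for the smooth topology.

Let $C$ be a smooth projective curve of genus at least $2$. A \emph{chain of type} $(a_1,\dots,a_N)\in C^N$ is a sequence of vector bundles $\cM_0\subset\dots\subset\cM_N$ on $C$ with $\cM_i/\cM_{i-1}\simeq\cO_{a_i}$. The stack of chains of rank $r$ is a tower of $\bbP^{r-1}$-bundles over $\Bun_r\times C^N$, whether we project to the first or to the last term.

Let $\bbV$ be an irreducible local system of rank $r$ on $C$. By \cite[1.3, 1.5]{FGV} and \cite{Ga}, there is a nonzero perverse sheaf $A$ on $\Bun_r$, irreducible on each component, with the following two properties.
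\begin{itemize}
\item[(A1)] Pulling $A$ back along $\cM_N$ and pushing forward along $(\cM_0,a_1,\dots,a_N)$ gives a shift of $A\boxtimes\bbV^{\boxtimes N}$.
\item[(A2)] The pull-back of $A$ along $(\cM,a)\mapsto\cM(a)$ is $A\boxtimes\det\bbV$.
\end{itemize}
Over $\bbC$ this theorem is proved with $\mathcal D$-modules. Locally in the smooth topology, $A$ is obtained from $\bbV$ by the six operations, intermediate extensions, and Fourier transforms of conic objects. The latter are homogeneous Fourier transforms \cite{La}, which are composites of the six operations. So $A$ is of geometric origin if $\bbV$ is.

\begin{proposition}\label{prop:hecke}
Let $\bbV$ be irreducible of rank $r$ and of geometric origin. Let $x\in C$, $N=r+1$ and $\ux=(x,\dots,x)\in C^N$. There are an $\fS_N$-stable open neighborhood $S$ of $\ux$, a smooth projective morphism $p:Y\to S$, and a lift of the action of $\fS_N$ to $Y$ over the complement of the diagonals, such that:
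\begin{itemize}
\item[(a)] the specializations $\gamma_\sigma\in\End M(Y_{\ux})$ of the elements $\sigma\in\fS_N$ satisfy $\sum_\sigma\sgn(\sigma)\gamma_\sigma=0$;
\item[(b)] for some $j$ there is a nonzero equivariant map $R^jp_*\bbC\to\bbV^{\boxtimes N}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Construction.} Choose two further points $x',x''$ of $C$. Let $Q_l(\cM)$ be the variety of chains of length $l$ and type $(x',\dots,x')$ starting at $\cM$. We pull $A$ back to it along the last term.

By (A2), the set of bundles at which $A$ has nonzero stalk is stable under tensoring with line bundles. On $C\setminus x'$, a bundle is determined by its rank and determinant, and the Picard group is divisible. Hence every $\cM$ embeds in a member of this set with quotient supported at $x'$. Since $\bbC$ is uncountable, there are an integer $l$ and an irreducible open substack $\cB_0\subset\Bun_r$ of finite type such that $A|_{Q_l(\cM)}\ne0$ for all $\cM\in\cB_0$.

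Let $\cB$ be an open substack of finite type containing the terms of all chains of length $l+N$ which start in $\cB_0$. We equip all bundles with a trivialization along a large multiple of $x''$, keeping the same notation. Then $\cB$ is a smooth quasi-projective scheme (cf.\ \cite[Lemma~3.1]{Va}), and the trivializations propagate along chains whose type avoids $x''$. On the component of $\cB$ containing the last terms, $A$ is a summand of a shift of $R\pi_*\bbC$ for some projective $\pi:Z\to\cB$ with $Z$ smooth and irreducible.

Choose a general $\cM\in\cB_0$. Let $T\subset Q_l(\cM)$ be a general complete intersection of very ample divisors, of codimension equal to the dimension of the support of $A|_{Q_l(\cM)}$. Then $A|_T$ has finite nonempty support, so $R\Gamma(T,A)\ne0$. For $\tau\in T$ let $\cM_\tau$ be the last term of $\tau$. Let $Y\to(C\setminus x'')^N$ parametrize a point $\tau\in T$, a chain $\cM_\tau=\cM_0\subset\dots\subset\cM_N$, and a point of $Z$ over $\cM_N$. It is projective over the base.

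The variety of chains of type $(x',\dots,x',\ux)$ starting in $\cB_0$ is smooth over $\cB$ via the last term. Its fiber product with $Z$ is therefore smooth. By generic smoothness over $\cB_0$ and Bertini's theorem, $Y_{\ux}$ is smooth of the expected dimension. So $Y$ is smooth over an $\fS_N$-stable neighborhood $S$ of $\ux$. A chain whose type consists of distinct points is determined by its type and by $\cM_0\subset\cM_N$. This gives the action of $\fS_N$.

\emph{Proof of} (a). Let $\cY\to Z\times S$ be the variety of chains of length $N$ ending at $\pi(z)$, $z\in Z$. Let $\mathrm{St}\subset\cY_{\ux}\times_Z\cY_{\ux}$ be the locus where the two subsheaves $\cM_0\subset\pi(z)$ coincide. The closure of the graph of $\sigma$ on $\cY$ has a refined restriction $\delta_\sigma$ over $\ux$, which is a cycle class on $\mathrm{St}$ of dimension $\dim\cY_{\ux}$. Refined pull-backs commute with each other, so $\gamma_\sigma$ is the image of the refined pull-back of $\delta_\sigma$ along $T\to\cB$. It suffices to show that $\delta=\sum\sgn(\sigma)\delta_\sigma$ vanishes on $\mathrm{St}$.

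Let $Q$ be the fiber of $\cY_{\ux}$ over a point $z$. The map $\nu$ on $Q$ which remembers only $\cM_0$ is a convolution morphism for the affine Grassmannian, hence is semismall \cite[\S4]{MV}. Thus $\delta$ is a cycle of top dimension on $\mathrm{St}$, and its vanishing can be tested over a general $z$. There, cycles of top dimension embed in $\End(R\nu_*\bbC)$ \cite[\S8.9]{CG}. This algebra acts faithfully on $H^*(Q)$, because cohomology is faithful on the Satake category \cite{MV}.

The cohomology of the fibers of $\cY_z\to S$ has a flat basis of monomials $\prod_i c_1(\cM_i/\cM_{i-1})^{e_i}$ with $0\le e_i<r$. Off the diagonals, $\fS_N$ permutes the line bundles $\cM_i/\cM_{i-1}$. So $\delta$ acts on $H^*(Q)\simeq(\bbC^r)^{\otimes N}$ as the antisymmetrizer, which is zero since $N>r$.

\emph{Proof of} (b). By (A1) and proper base change, a shift of $R\Gamma(T,A)\otimes\bbV^{\boxtimes N}$ is a summand of $Rp_*\bbC$. So the $\fS_N$-module $W=\Hom(R^jp_*\bbC,\bbV^{\boxtimes N})$ is nonzero for some $j$. As $\bbV^{\boxtimes N}$ is irreducible, the equivariant map $R^jp_*\bbC\to W^\vee\otimes\bbV^{\boxtimes N}$ is surjective. By (a), the stalk $W^\vee\otimes\bbV_x^{\otimes N}$ does not contain the sign representation. But $\bbV_x^{\otimes N}$ contains every irreducible representation except the sign, by Schur--Weyl duality. Hence $\fS_N$ acts trivially on $W$.
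\end{proof}

\section{Affine varieties}\label{sec:affine}
From here to the end of \S\ref{sec:proof} we assume (B).

\begin{theorem}\label{thm:affine}
Let $U$ be a smooth affine variety of pure dimension $n$, and let $\cK$ be a Kummer motive on $U$. Then $\Gamma_c(U,\cK)\to\Gamma(U,\cK)$ factors through a motive of parity $n$.
\end{theorem}

\begin{proof}
Passing to a finite \'etale covering, we may assume that $\cK=\one$. We may also assume that $U$ is connected and $n\geq1$. Choose a smooth projective compactification $\overline U$ whose boundary $\bigcup D_i$ is a simple normal crossing divisor supporting a very ample divisor $\sum a_iD_i$ with all $a_i\ge2$. Let $P\subset\cO(U)$ be the space of sections of this divisor; it contains $1$. Fix a character $\chi$ of prime order $m>\sum a_i$, and put
$$q:\cU=\{(x,s)\in U\times P\mid s(x)\ne0\}\too P,\qquad E=q_!\cL_\chi(s(x)).$$

Let $P^\circ$ be the open set of sections whose divisor is smooth and transversal to the boundary strata. Over $P^\circ$ we have $E\simeq q_*\cL_\chi(s(x))$, by Lemma~\ref{lem:clean}(i). By Artin's vanishing theorem, the realization of $E$ there is a local system $\bbE$ placed in degree $n$. Its rank $\rho=|\chi(\cU_s)|$ is positive once $\sum a_iD_i$ is chosen sufficiently ample. The isomorphism $q_!\to q_*$ factors through any smooth compactification of the cyclic covering. So $E$ is a relative Chow motive over a dense open subset $P'\subset P^\circ$. Let $k\subset\bbC$ be a countable algebraically closed field over which these data are defined.

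\emph{Step 1: for every $N$, the generic fiber of $E^{\boxtimes N}$ over $P_k^N$ has only scalar endomorphisms, even after a purely transcendental extension.}

Consider the variety
$$J=\{(x,x',s,z,z')\mid z^m=s(x)\ne0,\ z'^m=s(x')\ne0\}.$$
Since $E=q_!\cL_\chi=q_*\cL_\chi$, the endomorphisms in question form a quotient of an isotypic part of $\CH^{nN}(J^N)_\Lambda$. The character is nontrivial on each of the $N$ factors $\mu_m^2$. As $P$ is very ample, the open set $\{x\ne x'\}\subset J$ is an affine bundle over $(U^2\setminus\Delta)\times\bbG_m^2$, with coordinates $z,z'$ on the torus. Hence $\mu_m^2$ acts trivially on the Chow groups of its product with any variety. So the isotypic part is supported on $\{x=x'\}^N$. This locus has codimension $nN$, and its components are permuted transitively. The isotypic part therefore has dimension at most one.

\emph{Step 2: let $c:\bbA^1\to P$ be a polynomial map of degree $\rho$ whose coefficients are algebraically independent over $k$. The local monodromies of $c^*\bbE$ have order dividing $2m$.}

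At infinity the monodromy is a scalar of order dividing $m$, because the leading coefficient of $c$ lies in $P^\circ$. The complement of $P^\circ$ is the cone over the union of the dual varieties of the closed strata of $\overline U$. The curve $c$ meets it transversally at general points. By biduality, the divisor corresponding to such a point has a single nondegenerate tangency, with a single stratum $\bigcap_{i\in I}D_i$, where $I$ may be empty. In suitable analytic coordinates, with $t$ a local parameter on the curve,
$$s=\Bigl(\sum_{i\in I}x_i+\sum_{j\notin I}x_j^2-t\Bigr)\prod_{i\in I}x_i^{-a_i}$$
up to a unit. This function is homogeneous of weight $e=2(1-\sum_{i\in I}a_i)$ if $x_i$, $x_j$ and $t$ have weights $2$, $1$ and $2$. So the square of the monodromy $\theta$ acts on the vanishing cycles by $\zeta^e$, with $\zeta$ a primitive $m$-th root of unity. Our choices ensure that $\zeta^e\neq1$. Since $\theta$ acts trivially on the cohomology of the special fiber, $(\theta-1)(\theta^2-\zeta^e)=0$. Hence $\theta^{2m}=1$.

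\emph{Step 3: the generic fiber of $E$ over $P_k$ has parity $n$.}

Put $C_0=c^{-1}(P')$; it contains $0$. Choose a cyclic covering $C\to\bbP^1$ of degree $2m$ and genus at least $2$ which is totally ramified over $0$ and over $\bbP^1\setminus C_0$. Let $x$ be the point over $0$. By Step~2, the pull-back of $\bbE$ extends to $C$. It is semisimple \cite{De1}. Choose an irreducible summand $\bbV$ and apply Proposition~\ref{prop:hecke}. We obtain $N\le\rho+1$ and $Y\to S$, with relative motive $G$.

Let $\fS_N$ act on $E^{\boxtimes N}$ by permutations twisted by $\sgn^n$. On $\bbE^{\boxtimes N}$ this induces the plain permutation action. Put $\epsilon=\sum\sgn(\sigma)\sigma$. We must show that $\epsilon$ vanishes on $E_{c(0)}^{\otimes N}$.

By (b), there is a nonzero equivariant flat map $\phi_0$ from the realization of $G$ to that of $E^{\boxtimes N}$. By the theorem of the fixed part \cite[4.1.1]{De1}, $\phi_0$ comes from a class on a smooth compactification of the fiber product of the two smooth projective families. Let $M$ be the appropriate twist of the motive of this compactification. Restriction to the fibers gives a morphism of relative Chow motives
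$$\phi:M\otimes G\too E^{\boxtimes N}$$
whose contraction with some class in $H^*(M,\bbC)$ is $\phi_0$. We average $\phi$ over $\fS_N$ at the generic point of $S$, with trivial action on $M$. The contraction is still $\phi_0$. Thus $\phi$ is equivariant and homologically nonzero. By (a) and \S\ref{sub:rel}, we have $\epsilon\circ\phi_{\ux}=0$.

By (B), $\phi$ is numerically nonzero. So there is a morphism $\psi$ in the opposite direction, over the generic point of $S$, with $\tr(\phi\psi)\ne0$. Extend $\phi\psi$ over the preimage of $C_0^N$ and push it forward to $C_0^N$. As $\ux$ is the only point over the origin, we obtain an endomorphism $u$ of $E^{\boxtimes N}$ over $C_0^N$ with
\begin{equation}\label{eq:u}
\tr(u)\ne0,\qquad\epsilon\circ u_0=0.
\end{equation}

Let $k_1$ be generated over $k$ by the coefficients of $c$. Spread $u$ out over a smooth $k_1$-variety, specialize at a closed point, and push forward to $k_1$. This preserves \eqref{eq:u}, so we may assume that $u$ is defined over $k_1$. Since $N\le\rho+1$, Lagrange interpolation shows that $k_1(C_0^N)$ is purely transcendental over $k(P^N)$. By Step~1, $u$ is a scalar at the generic point, and this scalar is nonzero. Then $u_0$ is the same scalar, so $\epsilon=0$ on $E_{c(0)}^{\otimes N}$. The point $c(0)$ is generic over $k$, which proves the claim.

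\emph{Step 4.} Choose $s\in P$ generic over $k$ and restrict $q$ to the line $y\mapsto1+ys$. The fiber over $y=0$ is $U$, with trivial Kummer motive. By (N3), the map $\Gamma_c(U,\one)\to\Gamma(U,\one)$ factors through $\Psi(E_{1+ys})$. This motive has parity $n$ by Step~3 and (N1).
\end{proof}

\begin{corollary}\label{cor:schur}
Every Chow motive is killed by some Schur functor.
\end{corollary}
\begin{proof}
The motives killed by a Schur functor form a thick subcategory of $\DM(\bbC)$ \cite{Ma}. Let $X$ be smooth and projective, with smooth hyperplane section $Y$, and put $U=X\setminus Y$. By induction, $M(Y)$ lies in this subcategory. So both maps $\Gamma_c(U,\one)\to M(X)\to\Gamma(U,\one)$ are invertible in the Verdier quotient. Their composite is zero there, by Theorem~\ref{thm:affine}. Hence $M(X)$ is zero in the quotient.
\end{proof}

\section{Local invariant cycles}\label{sec:fiber}
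Fix a fiber functor $V$ and let $\omega$ be as in \S\ref{sub:weights}. Let $C_0=\bbG_m\setminus\Sigma$, with $\Sigma$ finite and nonempty. Let $q:\cU\to C_0$ be an affine morphism of relative dimension $n$, such that $\cU$ is the complement of a relative normal crossing divisor in a smooth projective family. Let $\cK$ be a Kummer motive on $\cU$ which is ramified along every component of that divisor. Put $E=q_!\cK\simeq q_*\cK$.

\begin{proposition}\label{prop:lic}
The part of $\omega(\partial E)$ of parity $n$ has weights $\le0$.
\end{proposition}

\begin{proof}
The algebraic closure of $\bbC(y)$ is isomorphic to $\bbC$, so Theorem~\ref{thm:affine} applies over it. Hence the generic fiber of $E$ has parity $n$, and so do $\Psi E$ and $\Upsilon E$. Let $\rho=\dim\omega(\Psi E)$.

Suppose that $v\in\omega(\partial E)$ is nonzero, of parity $n$ and of weight $\ge1$. By (N2), the kernel of $\omega(\partial E)\to\omega(\Psi E)$ has parity $n+1$. So $v$ has nonzero image in $\omega(\Psi E)$. Put $G=E\otimes E$. By (N1) and (N2), the product $v^2\in\omega(\partial G)$ is nonzero. It is even and has weight $\ge2$.

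Let $h$ be a polynomial with zero set $\Sigma$, and put $G_\chi=G\otimes\cL_\chi(h)$. Then $\partial G_\chi\simeq\partial G$. For $l\ge1$ let
$$\mu:C_0^l\too\bbP^1\setminus\{0\},\qquad\mu(y_1,\dots,y_l)=y_1\cdots y_l.$$
The map $(h(y_1),\dots,h(y_l),\mu)$ is proper: bounding the $h(y_i)$ in $\bbG_m$ keeps the $y_i$ away from $\Sigma\cup\{\infty\}$, and then bounding $\mu$ away from $0$ keeps them away from $0$. Fix a large $l$. By Lemma~\ref{lem:clean}(ii) we can choose $\chi_1,\dots,\chi_l$ such that $\mu_!\simeq\mu_*$ on $G_{\chi_1}\boxtimes\dots\boxtimes G_{\chi_l}$, and such that the same holds for each factor separately. Let $Q$ be the common direct image of the product. We obtain triangles
\begin{gather}
\Gamma_c(C_0,G_{\chi_i})\too\Gamma(C_0,G_{\chi_i})\too\partial G,\label{eq:t1}\\
\textstyle\bigotimes_i\Gamma_c(C_0,G_{\chi_i})\too\bigotimes_i\Gamma(C_0,G_{\chi_i})\too\partial Q.\label{eq:t2}
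\end{gather}

The weights of $\omega(\Gamma_c(C_0,G_{\chi_i})[1])$ are $\le1$. So $v^2$ lifts to $\omega\Gamma(C_0,G_{\chi_i})$, and the even part of this space has dimension $b_i\ge1$. Its super dimension is $-e$, where $e=|\Sigma|\rho^2$. Its odd part thus has dimension $e+b_i$. By Theorem~\ref{thm:affine} for the variety $\cU\times_{C_0}\cU$ of dimension $2n+1$, the first map in \eqref{eq:t1} has purely odd image. Now \eqref{eq:t2} gives
\begin{equation}\label{eq:lower}
\dim\omega(\partial Q)\ \ge\ \prod_i(e+2b_i)-\prod_i(e+b_i)\ \ge\ (e+2)^l-(e+1)^l.
\end{equation}

On the other hand, the generic fiber of $Q$ is both $\Gamma_c$ and $\Gamma$ of a Kummer motive on a smooth affine variety over $\bbC(y)$. By Theorem~\ref{thm:affine} it has a parity, and so does $\Psi Q$. A general fiber of $\mu$ is the complement in $\bbG_m^{l-1}$ of the translated subtori $y_i=a$, $a\in\Sigma$. By inclusion--exclusion its Euler characteristic is $\pm\, l|\Sigma|^{l-1}$, since only the zero-dimensional intersections contribute. By (N2),
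$$\dim\omega(\partial Q)\ \le\ 2\dim\omega(\Psi Q)\ =\ 2\rho^{2l}\,l\,|\Sigma|^{l-1}\ =\ 2\rho^2\,l\,e^{l-1}.$$
As $e$ and $\rho$ do not depend on $l$, this contradicts \eqref{eq:lower} for large $l$.
\end{proof}

\section{Proof of Theorem~\ref{thm:fiber}}\label{sec:proof}

\subsection{Existence of fiber functors}
We prove (i), following \cite[\S2]{De3}. By duality it suffices to treat a morphism $z:\one\to M$. Assume that $z$ is not $\otimes$-nilpotent.

We work with commutative algebras in the category of $\Lambda$-linear presheaves of super vector spaces on $\Chow$, endowed with Day convolution. Evaluation at $\one$ commutes with colimits, so filtered colimits of nonzero algebras are nonzero. The algebra $R_0=\Sym(M)/(z-1)$ is the colimit of the $\Sym^jM$ under multiplication by $z$. It is nonzero, and over it $z$ has a retraction.

Let $P$ be a dualizable module over a nonzero algebra $R$, with coevaluation $\delta$. If $\Sym^jP\ne0$ for all $j$, then $R'=\Sym_R(P\oplus P^\vee)/(\delta-1)$ is nonzero. Indeed, its degree zero part is the colimit of the $\Sym^jP\otimes\Sym^jP^\vee$, and the unit maps to the coevaluations. Over $R'$, the module $P$ has a free even summand of rank one. Likewise, if $\Alt^jP\ne0$ for all $j$, we can split off a free odd summand. If neither case occurs, then a tensor power of $P$ vanishes, and so $P=0$.

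Apply this repeatedly to $M'\otimes R$, for a Chow motive $M'$. The process stops, by Corollary~\ref{cor:schur}, because a given Schur functor kills only super vector spaces of bounded dimension. By transfinite induction we obtain a nonzero $R_0$-algebra $R$ over which all Chow motives are free of finite rank. Choose a homomorphism from the supercommutative ring $R(\one)$ to a field $K$. Then $V(M')=(M'\otimes R)(\one)\otimes_{R(\one)}K$ is a fiber functor. The map $V(z)$ has a retraction, so it is nonzero.

\subsection{Hyperplane sections}
We turn to (ii). Fix $V$ and a basis of the even line $V(\one\langle1\rangle)$. Let $X$ be smooth and projective of pure dimension $n\ge1$, and let $L$ be a very ample line bundle. We also write $L$ for the operator given by its first Chern class. Let $\iota:Y\to X$ be the smooth zero locus of a section $s_0$ of $L$. We have $\iota_*\iota^*=L$ on $V(X)$ and $\iota^*\iota_*=L$ on $V(Y)$. Let $s_1$ be a general section and put $Z=Y\cap\{s_1=0\}$.

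\begin{lemma}\label{lem:key}
\emph{(a)} The space of $w\in V(Y)$ with $\iota_*w=0$ and $w|_Z=0$ is purely of parity $n-1$.

\emph{(b)} If $u\in V(X)$ has parity $n-1$, $Lu=0$ and $u|_Z=0$, then $u=\iota_*w$ for some $w$ with $Lw=0$.
\end{lemma}

\begin{proof}
View $s_0$ and $s_1$ as functions on the total space of $L^{-1}$. Let $\cX$ be the open subset $\{s_1\ne1\}$, let $q=s_0:\cX\to\bbA^1$, and let $\cK=\cL_\chi(1-s_1)$ with $\chi$ of order two.

The variety $\cX$ is the complement, in the blow-up of $X\times\bbA^1$ along $Y\times0$, of the proper transforms of $\{s_0=0\}$ and $\{s_0=ys_1\}$. These divisors are smooth and transversal, and $\cK$ is ramified along both. So $\overline E:=q_!\cK\simeq q_*\cK$. Proposition~\ref{prop:lic} applies to the restriction $E$ of $\overline E$ to a suitable $C_0$.

The fiber $q^{-1}(0)$ is the transversal union of the zero section $X$ and of $P=\cX|_Y$. They meet along $Y$. By Lemma~\ref{lem:clean}(i) we have $M_P:=\Gamma_c(P,\cK)\simeq\Gamma(P,\cK)$, so $M_P$ is a Chow motive. Let $g:M(Y)\langle-1\rangle\to M_P$ be the Gysin map. Over $Y\setminus Z$, the fibers of $P\to Y$ are copies of $\bbG_m$ with a nontrivial Kummer motive. So the $!$-direct image of $\cK$ on $Y$ is supported on $Z$, and $g$ factors through restriction to $Z$. Moreover, $g$ followed by restriction to $Y$ is $-L$.

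Base change, purity and Mayer--Vietoris give triangles
\begin{gather*}
M(Y)\langle-2\rangle\xrightarrow{(\iota_*,-g)}(M(X)\oplus M_P)\langle-1\rangle\too i^!\overline E,\\
i^*\overline E\too M(X)\oplus M_P\too M(Y).
\end{gather*}
Thus $\omega(i^!\overline E)$ consists of the cokernel of $(\iota_*,-g)$ in weight $0$ and of its kernel, with reversed parity, in weight $1$. The space $\omega(i^*\overline E)$ has weights $\le0$, and its weight $0$ part embeds in $V(X)\oplus V(M_P)$. The triangle $\partial E[-1]\to i^!\overline E\to i^*\overline E$ and Proposition~\ref{prop:lic} show that
$$\alpha:\omega(i^!\overline E)\too\omega(i^*\overline E)$$
is injective in parity $n+1$.

Since $\alpha$ vanishes in weight $1$, the kernel of $(\iota_*,-g)$ on $V(Y)$ has parity $n-1$. This proves (a). For $u$ as in (b), $\alpha$ sends the class of $(u,0)$ to $(-Lu,g\iota^*u)=0$. Hence $u=\iota_*w$ with $gw=0$, and then $Lw=0$.
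\end{proof}

\begin{lemma}\label{lem:dec}
On $V(X)$ we have $\ker L=\ker\iota^*$, and the elements of $\ker L$ of parity $n-1$ lie in $\im L$. Moreover $V(Y)=\im\iota^*\oplus\ker\iota_*$, and $\ker\iota_*$ has parity $n-1$.
\end{lemma}
\begin{proof}
By induction on $n$, an element of $V(Y)$ killed by $L$ restricts to zero on $Z$; for $n=1$ this is trivial. So $\ker\iota_*$ has parity $n-1$, by Lemma~\ref{lem:key}(a).

Let $Lu=0$. Then $\iota^*u\in\ker\iota_*$, and hence $u|_Z=0$. If $u$ has parity $n$, it follows that $\iota^*u=0$. If $u$ has parity $n-1$, Lemma~\ref{lem:key}(b) gives $u=\iota_*w$ and $\iota^*u=Lw=0$. Thus $\ker L=\ker\iota^*$, which means that $\im\iota^*\cap\ker\iota_*=0$. The maps $\iota^*$ and $\iota_*$ are transposes of each other, so they have the same rank. This gives the decomposition of $V(Y)$. Finally, the decomposition implies $\im\iota_*=\im L$.
\end{proof}

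\subsection{The filtration}
Decompose $V(X)$ into Jordan blocks for $L$, each of pure parity. In a block $u,Lu,\dots,L^{a-1}u$, give $L^ju$ the degree $n-a+1+2j$. Let $F^iV(X)$ be the span of the basis vectors of degree $\ge i$. Up to reindexing, this is the monodromy filtration of $L$. It is independent of the decomposition, and compatible with duals and tensor products \cite[\S1.6]{De2}. Since $L^{n+1}=0$, all degrees lie in $[0,2n]$. For $n=0$ everything is put in degree $0$.

By Lemma~\ref{lem:dec}, $V(Y)\simeq V(X)/\ker L\oplus\ker\iota_*$. So a block of size $a\ge2$ in $V(X)$ restricts to a block of size $a-1$ in $V(Y)$, with the same initial degree. The other blocks of $V(Y)$ have size one. The blocks of size one in $V(X)$ have parity $n$. By induction, $\mathrm{gr}^i_FV(X)$ has parity $i$.

The same description shows that $\iota^*$ preserves degrees, that $\iota_*$ raises them by two, and that $\mathrm{gr}^i\iota^*$ is bijective for $i<n-1$ and injective for $i=n-1$. It also gives
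\begin{equation}\label{eq:rec}
F^iV(X)=\begin{cases}(\iota^*)^{-1}F^iV(Y)&\text{if }i\le n,\\ \iota_*F^{i-2}V(Y)&\text{if }i\ge n+1.\end{cases}
\end{equation}

\emph{The filtration is independent of $L$.} We argue by induction on $n$. Let $F'$ be defined by a second very ample bundle, with a smooth divisor $\iota':Y'\to X$ transversal to $Y$. For $i\le n-1$ and for $i\ge n+2$, two applications of \eqref{eq:rec} express $F^i$ and $F'^i$ in the same way in terms of $Y\cap Y'$. So they agree in this range. In parity $n$ we have $F^n=F^{n-1}$ and $F^{n+1}=F^{n+2}$, and nothing remains to be shown. In parity $n-1$ we have $F'^n=F'^{n+1}=\iota'_*F^{n-1}V(Y')$. By base change through $Y\cap Y'$, this space restricts into $F^{n+1}V(Y)$. So $F'^n\subset F^n$ by \eqref{eq:rec}, and equality follows by symmetry.

Using the polarization $L\boxtimes L'$ on a product, we deduce that $V(X\times X')\simeq V(X)\otimes V(X')$ is an isomorphism of filtered spaces.

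\emph{The class of a cycle of codimension $c$ lies in $F^{2c}$.} Again we use induction on $n$. If $2c\le n$, restrict to $Y$ and apply \eqref{eq:rec}. If $2c>n$, the cycle has dimension less than $n/2$. With rational coefficients it is then equivalent to a combination of smooth subvarieties \cite[5.8]{Kl1}. A smooth subvariety of dimension less than $n/2$ lies in a smooth very ample divisor \cite{KA}. We conclude by induction and \eqref{eq:rec}.

Since $L$ is self-adjoint, $F^i$ and $F^j$ are orthogonal for the Poincar\'e pairing when $i+j>2n$. A morphism $M(X)\to M(X')$ has its class in $F^{2n}V(X\times X')$, so it preserves $F$. Hence $H=\mathrm{gr}_FV$ is a symmetric monoidal functor from $\Chow$ to graded vector spaces. It places the Lefschetz motive in degree $2$ and $M(X)$ in degrees $[0,2n]$. Such a functor provides Poincar\'e duality, the K\"unneth formula and the cycle maps \cite[4.2.5]{An}.

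The weak Lefschetz theorem was proved above, and the hard Lefschetz theorem holds by the definition of $F$. Finally, $H^0(X)$ is a line for connected $X$: weak Lefschetz reduces this to curves, where it holds because $h^1$ is oddly finite dimensional \cite{Ki}. Thus $H$ is a Weil cohomology. \qed

\section{Remaining proofs}\label{sec:rest}
We now use rational coefficients. Recall that $\otimes$-nilpotent endomorphisms are nilpotent, that Kimura finiteness passes to summands, and that numerically trivial endomorphisms of a Kimura-finite object form a nilpotent ideal \cite{Ki,AK}. An evenly or oddly finite dimensional object of dimension zero is zero.

\subsection*{Theorem~\ref{thm:crit}}
The implication (i)$\Rightarrow$(ii) is \cite[Thm.~2.1]{Ta}.

(ii)$\Rightarrow$(iii). By \cite[Thm.~1.1]{Ta}, the orbit category of Chow motives under the Tate twist embeds as a full tensor subcategory in $\KMM_\bbQ^\natural$. A Weil cohomology $H$ defines a tensor functor from this orbit category to super vector spaces. The projector onto the even summand of $NC(X)$ is therefore a correspondence of mixed degree which acts on $H^*(X)$ as the even projector. Its component of degree zero acts in the same way.

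(iii)$\Rightarrow$(iv). Let $R=\End M(X)$, and extend coefficients to a common algebraically closed field. Let $W$ be the value on $X$ of a Weil cohomology or of a fiber functor. The virtual $R$-module $[W^{\mathrm{even}}]-[W^{\mathrm{odd}}]$ does not depend on $W$, because its character is the categorical trace. If the sign conjecture holds for $W$, then $W^{\mathrm{even}}$ and $W^{\mathrm{odd}}$ have no common simple constituent. The virtual module then determines $\dim W$.

(iv)$\Rightarrow$(i). Let $b$ be the total Betti number of $X$ and let $V$ be a fiber functor. By Theorem~\ref{thm:fiber}(ii), $\dim V(X)=b$. Betti cohomology satisfies the sign conjecture, by (B). So the preceding paragraph shows that, in each parity, $V(X)$ and the Betti cohomology have the same composition factors. If $f\in R$ is homologically trivial, it follows that $V(f^b)=0$ for all $V$. By Theorem~\ref{thm:fiber}(i), $f$ is nilpotent.

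The even Betti projector thus lifts to an idempotent of $R$, giving $M(X)=M_+\oplus M_-$. Comparing composition factors again, $V(M_+)$ is even and $V(M_-)$ is odd. Hence $\Alt^{b+1}M_+$ and $\Sym^{b+1}M_-$ are killed by all fiber functors. They vanish by Theorem~\ref{thm:fiber}(i).

\subsection*{Theorem~\ref{thm:main}}
For any Weil cohomology, the Lefschetz conjecture implies that the K\"unneth projectors are algebraic \cite{Kl2}. So (B) and condition (iii) of Theorem~\ref{thm:crit} both hold.

\subsection*{Theorem~\ref{thm:K3}}
We check condition (iv) of Theorem~\ref{thm:crit}. Let $H$ be a Weil cohomology. The Euler characteristic of $H^*(X)$ is the self-intersection of the diagonal, so it is independent of $H$.

A K3 surface carries an ample divisor supported on rational curves \cite[Ch.~13]{Hu}. Multiplication by its class on $H^1(X)$ factors through copies of $H^1(\bbP^1)=0$. By hard Lefschetz, $H^1(X)=H^3(X)=0$. Hence $\dim H^*(X)=24$.

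For an abelian variety or a product of curves, the same cycles induce the K\"unneth projectors in all Weil cohomologies. So the individual Betti numbers are independent of $H$. This property passes to a smooth very ample divisor: use weak Lefschetz below the middle degree, duality above it, and the Euler characteristic in the middle.

\subsection*{Theorem~\ref{thm:cons}}
(i) We follow Wildeshaus \cite{Wi}. By Theorem~\ref{thm:main} and (B), the category of Chow motives is Krull--Schmidt, and its radical consists of the homologically trivial morphisms. So the weight complex of a geometric motive $M$ is represented by a complex with homologically trivial differentials. The weight spectral sequence for the Betti realization degenerates at $E_2$, by Hodge theory. If $M$ has zero realization, then all terms of this complex have zero cohomology. Being Kimura-finite, they vanish. Thus $t(M)=0$, and so $M=0$.

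(ii) The motive of $\cA$ is a summand of $NC(X)$, so it is the sum of an evenly and an oddly finite dimensional object. Hochschild homology defines a tensor functor on $\KMM_\bbQ^\natural$ \cite[\S9]{Ta}, and it kills both summands. They therefore have dimension zero, and vanish.

(iii) In the Grothendieck ring of Chow motives we have
$$\sum_j[\Sym^jM(X)]\,t^j=\frac{\sum_j[\Sym^jM_-]\,t^j}{\sum_j[\Alt^jM_+]\,(-t)^j},$$
which is a quotient of polynomials. By \cite[Thm.~4.1]{Ta} and its proof, this series is $\zeta_{\mu_{GS}}(X;t)$, and its image in $K_0(\KMM_\bbQ^\natural)$ is $\zeta_{\mu_{NC}}(X;t)$.

\begin{thebibliography}{99}
\bibitem{An} Y.~Andr\'e, \emph{Une introduction aux motifs}. Panoramas et Synth\`eses 17, SMF, 2004.
\bibitem{AK} Y.~Andr\'e and B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"idales}. Rend. Sem. Mat. Univ. Padova 108 (2002).
\bibitem{Ao} K.~Aoki, \emph{The weight complex functor is symmetric monoidal}. Adv. Math. 368 (2020).
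\bibitem{Ay1} J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique}. Ast\'erisque 314--315 (2007).
\bibitem{Ay2} J.~Ayoub, \emph{The motivic vanishing cycles and the conservation conjecture}. In: Algebraic cycles and motives, LMS Lecture Notes 343, 2007.
\bibitem{Ay3} J.~Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}. J. Inst. Math. Jussieu 9 (2010).
\bibitem{Ay4} J.~Ayoub, \emph{Motives and algebraic cycles: a selection of conjectures and open questions}. In: Hodge theory and $L^2$-analysis, International Press, 2017.
\bibitem{Bo1} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes}. J. K-Theory 6 (2010).
\bibitem{Bo2} M.~Bondarko, \emph{Conservativity of realizations implies that numerical motives are Kimura-finite and motivic zeta functions are rational}. arXiv:1807.10791.
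\bibitem{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}. Birkh\"auser, 1997.
\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}. Springer, 2019.
\bibitem{De1} P.~Deligne, \emph{Th\'eorie de Hodge II}. Publ. Math. IH\'ES 40 (1971).
\bibitem{De2} P.~Deligne, \emph{La conjecture de Weil II}. Publ. Math. IH\'ES 52 (1980).
\bibitem{De3} P.~Deligne, \emph{Cat\'egories tensorielles}. Mosc. Math. J. 2 (2002).
\bibitem{FF} S.~Floccari and L.~Fu, \emph{The hyper-Kummer construction}. arXiv:2607.07528.
\bibitem{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{On the geometric Langlands conjecture}. J. Amer. Math. Soc. 15 (2002).
\bibitem{Fu} W.~Fulton, \emph{Intersection theory}. Second edition, Springer, 1998.
\bibitem{GL} O.~Gabber and F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}. Duke Math. J. 83 (1996).
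\bibitem{Ga} D.~Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}. Ann. of Math. 160 (2004).
\bibitem{Hu} D.~Huybrechts, \emph{Lectures on K3 surfaces}. Cambridge University Press, 2016.
\bibitem{Ki} S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some sense}. Math. Ann. 331 (2005).
\bibitem{Kl1} S.~Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}. Publ. Math. IH\'ES 36 (1969).
\bibitem{Kl2} S.~Kleiman, \emph{The standard conjectures}. In: Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994.
\bibitem{KA} S.~Kleiman and A.~Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}. Comm. Algebra 7 (1979).
\bibitem{La} G.~Laumon, \emph{Transformation de Fourier homog\`ene}. Bull. Soc. Math. France 131 (2003).
\bibitem{Ma} C.~Mazza, \emph{Schur functors and motives}. K-Theory 33 (2004).
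\bibitem{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}. Ann. of Math. 166 (2007).
\bibitem{OS} P.~O'Sullivan, \emph{Super Tannakian hulls}. arXiv:2012.15703.
\bibitem{Ta} G.~Tabuada, \emph{Chow motives versus non-commutative motives}. arXiv:1103.0200.
\bibitem{Va} Y.~Varshavsky, \emph{Moduli spaces of principal $F$-bundles}. Selecta Math. 10 (2004).
\bibitem{Vo} C.~Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}. Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{Wi} J.~Wildeshaus, \emph{Weights and conservativity}. Algebr. Geom. 5 (2018).
\end{thebibliography}

\end{document}
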